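\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cs}{\mathcal S}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the first invariant of a self-dual representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\noindent
Let $V$ be a complex vector space of dimension $N>0$ and $G\subset GL(V)$ a
reductive group, for instance a finite one. Denote by $d(G)$ the least degree of
a non-constant homogeneous $G$-invariant polynomial on $V$.

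Thompson's problem is to bound the degree of the first (semi-)invariant of a
finite group in terms of $N$. He conjectured in \cite{Th} that there is always a
semi-invariant of degree at most $CN$, and Tiep \cite{Ti} proved this with
$C=1184036$. Linear growth cannot be avoided, as is seen from the extraspecial
groups of odd order $p^3$ in $GL_p$. But these examples are not self-dual, and the
order of growth for self-dual modules has, to our knowledge, remained
undetermined. An orthogonal group has a quadratic invariant. So the problem
concerns the finite subgroups of $Sp(V)$, that is, the symplectic quotient
singularities.

For $N=2$, Klein's list gives $d(G)\le 12$. For large $N$, the best bound that we
know is $d(G)\le 2CN$, obtained by multiplying Tiep's semi-invariant by one of
the opposite weight. By the work of Guralnick and Tiep \cite{GT1,GT2}, a finite
subgroup of $Sp(V)$ has more invariants in $\cs^6V\otimes\cs^6V$ than $Sp(V)$ has,
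but this does not provide a {\it symmetric\/} tensor. Some small groups were
treated by machine computation in \cite{CS1,CS2}. For {\it connected\/} irreducible
groups the answer is due to Panyushev \cite{Pa}: either $G=Sp(V)$, or the square
of the moment map is a nonzero invariant of degree~4.

We prove that there is no growth at all. {\it If $V$ is self-dual and $G$ has a
non-constant invariant, then $d(G)\le 12$} (Theorem~\ref{main}). The value 12 is
attained by an irreducible finite group in every even dimension. It follows that
every nonzero real-valued character of a finite group has the trivial character
in one of its first twelve symmetric powers. Another consequence is that a compact
K\"ahler holomorphic symplectic manifold with infinite fundamental group has a
symmetric differential of degree at most 12, see Corollary~\ref{appl}.

In Section~\ref{quartic}, the moment map reduces the theorem to finite groups. A
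finite group has no Lie algebra, and we use instead a short $G$-orbit in
$\mathfrak{sp}(V)\simeq\cs^2V$. The power sums of its elements are invariants, and
the difficulty is to show that they are not all zero. This is done in
Section~\ref{ineq}, where the quaternionic structure of $V$ leads to two
inequalities of the kind known for spherical designs \cite{DGS}. Namely, if
$d(G)>12$, then $G$ has at least $\binom{N+7}{6}$ elements, and an isotropic
subspace of dimension $m>0$ has at least $\binom{m+4}{3}$ translates. In
Sections~\ref{red}--\ref{rest} we show that these inequalities fail for all but a
few of the relevant groups, and we treat those separately. This part depends on
the classification of finite simple groups, the Atlas \cite{At}, and two
computations from \cite{CS1,CS2}. The numerical data are collected in
Section~\ref{tables}.

\smallskip
{\sl Notation.} The symplectic form on $V$ is $\omega$, and $\chi$ is the
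character of $V$. If $\psi$ is a linear character of a subgroup, then $V_\psi$ is
the corresponding eigenspace. We write $q=p^f$ with $p$ prime,
$L_n(q)=PSL_n(q)$ and $U_n(q)=PSU_n(q)$. Since $V\simeq V^*$, invariants may be
sought either in $\C[V]$ or in the symmetric algebra $\cs(V)$.

\section{On quartic invariants of symplectic representations}\label{quartic}

\noindent
Our main result is the following.

\begin{thm}\label{main}
Let $V$ be a self-dual module over a complex reductive group $G$, not
necessarily connected. If $\C[V]^G\ne\C$, then $d(G)\le 12$. In particular, this
holds whenever $G$ is finite.
\end{thm}

The first step is a version of \cite[Prop.\,1.4]{Pa} for reducible modules and
normalisers. The test vector in the proof is taken from there.

\begin{prop}\label{moment}
Let $H\subset Sp(V)$ be connected and reductive. Then either the normaliser of $H$
in $Sp(V)$ has a nonzero invariant of degree $4$, or there is an orthogonal
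decomposition $V=V^H\oplus V_1\oplus\dots\oplus V_s$ with $H=\prod_i Sp(V_i)$.
\end{prop}

\begin{proof}
The trace form of $V$ is non-degenerate on $\h=\operatorname{Lie}H$. Define
$\mu:V\to\h$ by $\tr(\mu(v)x)=\omega(xv,v)$. The quartic $F(v)=\tr\mu(v)^2$ is
invariant under the normaliser. Assume $F=0$.

Let $U$ be a non-trivial simple submodule, with highest weight vector $u$ of weight
$\lambda$. Take $u'\in V$ of weight $-\lambda$ with $\omega(u,u')=1$. Then
$\mu(u+u')=\mu(u)+2t_\lambda+\mu(u')$, where $t_\lambda$ is the element of the
Cartan subalgebra dual to $\lambda$, and the outer terms have weights
$\pm2\lambda$. Hence
\[
 0=F(u+u')=4\tr t_\lambda^2+2\tr(\mu(u)\mu(u')).
\]
As $t_\lambda\neq0$ has rational eigenvalues, we get $\mu(u)\ne0$. Thus $U$ is not
isotropic, and $2\lambda$ is a root of the image of $H$ in $Sp(U)$. By
\cite[Cor.\,1.3]{Pa}, the last property means that this image is $Sp(U)$.

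The sum of two copies of $U$ would contain an isotropic copy. So the non-trivial
simple submodules $V_i$ are pairwise non-isomorphic and orthogonal. They
therefore belong to different simple factors of $H$, and $H=\prod_iSp(V_i)$.
\end{proof}

Let us say that a finite group $G\subset Sp(V)$ is {\it bad\/} if $-1\in G$ and
$d(G)>12$.

\begin{cor}
To prove Theorem~\ref{main}, it suffices to show that there are no bad groups.
\end{cor}

\begin{proof}
A self-dual module without quadratic invariants is a sum of simple symplectic
modules, so we may assume $G\subset Sp(V)$. Apply Proposition~\ref{moment} to the
identity component $H$. In the second case $\C[V]^G=\C[V^H]^{G/H}$ with $V^H\ne0$.
It remains to adjoin $-1$ to the finite image of $G$ in $Sp(V^H)$.
\end{proof}

\section{Two inequalities for groups without invariants of small degree}\label{ineq}

\noindent
Let $G\subset Sp(V)$ be finite. Choose a $G$-invariant Hermitian product and an
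antiunitary map $j$ commuting with $G$ such that $j^2=-1$ and
$\omega(v,w)=\langle v,jw\rangle$. If a linear map commutes with $j$, then its
eigenvalues, {\it including the real ones}, fall into pairs $z,\bar z$.

Fix $e\in\{1,2\}$. For $z=(z_1,\dots,z_m)$ with all $|z_a|\le1$, define $h_k(z)$ by
\[
 \prod_{a=1}^m|1-tz_a|^{-e}=\sum_{k\ge0}h_k(z)t^k\qquad(t\in\R,\ |t|<1).
\]

\begin{lem}\label{positive}
For each $r\geq 1$ there is a real linear combination
$\Phi=1+a_1h_2+\dots+a_rh_{2r}$ such that $\Phi(z)\ge0$ for all $z$, and
$\Phi(1,\dots,1)=\binom{em+r+1}{r}$.
\end{lem}

\begin{proof}
$1^o$. Let $\mathsf E$ be the mean value over the simplex
$\{u_a\ge0,\ \sum u_a=1\}$ with density proportional to $\prod u_a^{e/2-1}$. The
classical Dirichlet integral gives
\[
 \textstyle\prod_a b_a^{-e/2}=\mathsf E\,(\sum_a u_ab_a)^{-em/2}\qquad(b_a>0).
\]
Put $D=em+2$ and fix a unit vector $o\in\R^D$. By the Cauchy--Schwarz inequality,
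there is a point $\xi=\xi(u,z)$ of the closed unit ball with
$(\xi,o)=\sum u_a\re z_a$ and $|\xi|^2=\sum u_a|z_a|^2$. Then
$\sum u_a|1-tz_a|^2=|o-t\xi|^2$. Now $|o-t\xi|^{2-D}=\sum H_k(\xi)t^k$, where $H_k$
spans the space of harmonic polynomials homogeneous of degree $k$ that are
invariant under the stabiliser of $o$ in $O(D)$. Therefore
\[
 h_k(z)=\mathsf E\,H_k(\xi),\qquad h_k(1,\dots,1)=H_k(o).
\]

$2^o$. The restrictions to the unit sphere of the homogeneous polynomials of
degree $r$ form a space of dimension $R=\binom{D+r-1}{r}$. Let $K$ be its
reproducing kernel at $o$ for the invariant probability measure. Both $K(o)$ and
the mean of $K^2$ are equal to $R$. The function $K^2/R$ is even and zonal, of
degree $2r$ and mean 1. Hence it coincides on the sphere with a harmonic polynomial
$1+a_1H_2+\dots+a_rH_{2r}$. This polynomial equals $R$ at $o$, and it is
non-negative on the ball by the maximum principle. Now apply $1^o$.
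\end{proof}

\begin{prop}\label{order}
If $G$ is bad, then $|G/{\pm1}|\ge\binom{N+7}{6}>N^6/720$.
\end{prop}

\begin{proof}
Take $e=2$, $m=N/2$, $r=6$. If $g$ has eigenvalues $z_a,\bar z_a$, then $h_k(z)$ is
the trace of $g$ on $\cs^kV$. So $\Phi$ becomes a non-negative function on
$G/{\pm1}$ with mean 1. Its value at the identity is $\binom{N+7}{6}$.
\end{proof}

Let $W\subset V$ be an isotropic subspace of dimension $m>0$, so that $W\perp jW$.
Let $X(W)$ be the $G$-orbit of the unordered pair $\{W,jW\}$. We write $W'\in X(W)$
for a member of such a pair. Let $D_W$ be the operator equal to $1$ on $W$, to $-1$
on $jW$, and to $0$ on the orthogonal complement. Define $c_k(W,W')$ by
\begin{equation}\label{ck}
 \det(1-tD_WD_{W'})^{-1/2}=\sum_{k\ge0}c_k(W,W')\,t^k .
\end{equation}
For $k$ even, $c_k$ depends only on the two pairs.

\begin{prop}\label{orbit}
If $G$ is bad, then
\begin{itemize}
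\item[\sf (i)] $\sum_{W'\in X(W)}c_k(W,W')=0$ for $k=2,4,6$;
\item[\sf (ii)] $|X(W)|\ge\binom{m+4}{3}>m^3/6$.
\end{itemize}
\end{prop}

\begin{proof}
(i) For an orthonormal basis $w_a$ of $W$, set
$\sigma_W=\sum_a w_a\cdot jw_a\in\cs^2V$. This does not depend on the basis, and
$\sigma_{jW}=-\sigma_W$. Equip $\cs(V)$ with the Hermitian product
$\langle v^k,w^k\rangle=k!\langle v,w\rangle^k$. Let $\sigma=\frac12\sum A_{ab}x_ax_b$
and $\sigma'=\frac12\sum B_{ab}x_ax_b$, where $A,B$ are symmetric and $x_a$ is an
orthonormal basis of $V$. Bargmann's formula \cite[App.\,A]{Fo} says that
\[
 \sum_k\frac{\langle\sigma^k,\sigma'^k\rangle}{(k!)^2}\,t^k=\det(1-tA\bar B)^{-1/2}.
\]
For $\sigma=\sigma_W$, the antilinear map $v\mapsto A\bar v$ is $-D_Wj$. Since $j$
anticommutes with $D_{W'}$, we obtain $A\bar B=D_WD_{W'}$ for $\sigma'=\sigma_{W'}$.
Thus $(k!)^2c_k(W,W')=\langle\sigma_W^k,\sigma_{W'}^k\rangle$. For $k=2,4,6$, the sum
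$\sum_{W'\in X(W)}\sigma_{W'}^k$ is an invariant of degree $2k\le12$, hence zero.

(ii) The operator $D_WD_{W'}$ commutes with $j$, has norm $\le1$ and rank $\le2m$.
Therefore $c_k(W,W')=h_k(z)$ for some $z=(z_1,\dots,z_m)$, with $e=1$; and
$z=(1,\dots,1)$ if $W'=W$. Take $r=3$ in Lemma~\ref{positive}. By (i), the sum of
the values of $\Phi$ over $X(W)$ is $|X(W)|$. All terms are non-negative, and one of
them is $\binom{m+4}{3}$.
\end{proof}

\noindent{\bf Remarks.} 1. Our subspaces will be $W=\bigoplus_{\psi\in\Psi}V_\psi$,
where $\Psi$ is a set of characters of an abelian group commuting with $j$, and
$\Psi\cap\bar\Psi=\varnothing$. They are isotropic, since $jV_\psi=V_{\bar\psi}$.

2. If $D_W$ and $D_{W'}$ commute, then \eqref{ck} is of the form
$(1-t^2)^{-a}(1\pm t)^{-b}$ with $a,b\ge0$, so that $c_4\ge0$. We have
$c_4(W,W)=\binom{m+3}{4}>0$. In general, with $s_i=\frac12\tr(D_WD_{W'})^i$,
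\begin{equation}\label{newton}
 24c_4=s_1^4+6s_1^2s_2+3s_2^2+8s_1s_3+6s_4 .
\end{equation}

\section{On a bad group of minimal dimension}\label{red}

\noindent
Until the end of Section~\ref{rest}, $G$ is a bad group with $N$ minimal. The
following reduction is of the usual Aschbacher type, cf.\ \cite{GT1}.

\begin{prop}\label{simple}
$G$ has a normal quasisimple subgroup $S$ that is irreducible on $V$.
\end{prop}

\begin{proof}
$1^o$. A simple isotropic submodule is paired by $\omega$ with another simple
submodule, and this gives a quadratic invariant. The image of $G$ on a proper
non-degenerate submodule would be bad. Hence $V$ is simple.

$2^o$. Let $K$ be a normal subgroup, and $V_1,\dots,V_s$ its isotypic components.
The form $\omega$ pairs $V_i$ with a unique $V_{i'}$. Assume $s>1$. If $i'\ne i$,
then $\sum_i\omega(v_i,v_{i'})^2$ is a nonzero quartic invariant. If $i'=i$, then the
stabiliser of $V_1$ has an invariant of degree $\le12$ on $V_1$, by minimality. The
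sum of its $s$ translates is a nonzero $G$-invariant. So $s=1$.

Thus $V=A\otimes B$, where $A$ is a simple $K$-module and $K$ is trivial on $B$. The
form $\omega$ is the product of a symmetric and an alternating form. As $G$
normalises $\operatorname{End}A$ and $\operatorname{End}B$, it normalises the
corresponding connected group $Sp\otimes SO$. By Proposition~\ref{moment}, one of
$A,B$ is a line. In other words, $K$ is scalar or irreducible.

$3^o$. Let $K/{\pm1}$ be a minimal normal subgroup of $G/{\pm1}$. Then $K$ is
irreducible, with centre $\pm1$. If $K/{\pm1}$ is abelian, then $K$ is an
extraspecial 2-group. Take $x\in K$ with $x^2=-1$, and let $W$ be one of its
eigenspaces. For $W'\in X(W)$ we have $D_WD_{W'}\in K$. Non-central elements of $K$
have trace 0, so \eqref{ck} equals $(1\pm t)^{-N/2}$ or $(1\pm t^2)^{-N/4}$. Hence all
$c_4$ are positive, contrary to Proposition~\ref{orbit}(i).

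Therefore $K=\pm S_1\cdots S_r$, where the quasisimple groups $S_i$ commute and are
permuted transitively by $G$. Accordingly, $V=A_1\otimes\dots\otimes A_r$. The $A_i$
are self-dual of the same type, hence symplectic, and $G$ normalises
$Sp(A_1)\otimes\dots\otimes Sp(A_r)$. Proposition~\ref{moment} gives $r=1$.
\end{proof}

Set $T=S/Z(S)$. By Schur's lemma $|Z(S)|\le2$, and $G/{\pm1}$ embeds in $\Aut T$.
Thus $\chi|_S$ has Frobenius--Schur indicator $-1$, $N$ is even, and
\begin{equation}\label{aut}
 \tbinom{N+7}{6}\le|G/{\pm1}|\le|\Aut T| .
\end{equation}
We now go through the simple groups $T$. The sporadic groups and the other groups
of Table~3 are postponed to Section~\ref{rest}. The groups $A_5\simeq L_2(4)$,
$A_6\simeq Sp_4(2)'$, $L_3(2)$, $G_2(2)'$ and $U_4(2)$ are regarded as groups of
odd characteristic, $L_4(2)$ as $A_8$, and ${}^2G_2(3)'$ as $L_2(8)$.

\begin{prop}
$T\ne A_n$ for $n\ge7$.
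\end{prop}

\begin{proof}
Each simple $A_n$-module occurs once in an orthogonal $S_n$-module, so it is not
symplectic. Hence $S=2.A_n$. Let $g$ be the lift of order 3 of a 3-cycle, and $W$ its
eigenspace for $e^{2\pi i/3}$. Then $m=(N-\chi(g))/3$ and $|X(W)|\le\binom n3$. By
Proposition~\ref{orbit}(ii), $m\le n-4$.

The faithful irreducible characters of $2.A_5$ have degrees $2,2,4,6$ and values
$-1,-1,1,0$ at $g$. So $m\ge N/4$ and $N\le4(n-4)$. By Schur's theorem,
$N\ge2^{\lfloor n/2\rfloor-1}$, whence $n\le13$. For these $n$, only the basic spin
modules satisfy $N\le4(n-4)$, see \cite{At}. They have $m=N/2$, which forces $n\le9$.
But the basic spin modules are not self-dual for $n=7$, and are orthogonal for
$n=8,9$.
\end{proof}

\begin{prop}\label{large}
$T$ is not one of the groups in Table~2.
\end{prop}

\begin{proof}
The Schur multipliers of these groups have odd order, so $S=T$. The table gives
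numbers $a>|\Aut T|$ and $b$ with $b^6>720a$. By \cite{LS,Lu}, all non-trivial
irreducible characters of $T$ have degree at least $b$, except for one character in
each starred row. That character lies in the principal unipotent series and is
realisable over $\R$, see \cite{BC}. So $N\ge b$, contrary to \eqref{aut}.
\end{proof}

\section{Groups of Lie type in odd characteristic}

\noindent
Here $p$ is odd. Since $|Z(S)|\le2$, the group $S$ is a quotient of the simply
connected group of Lie type. The {\it odd Weil modules\/} of $Sp_{2n}(q)$ are those of
dimension $(q^n-1)/2$.

\begin{prop}\label{odd}
Suppose $T$ is of Lie type in odd characteristic and is not in Table~3. Then
$T=PSp_{2n}(q)$ and $V$ is an odd Weil module, where either $q=5$, $n\ge2$, or
$q=9$, $n\ge1$.
\end{prop}

\begin{proof}
$1^o$. Let $T=L_2(q)$. If $N\ge q-1$, then $\binom{N+7}{6}>fq^3>|\Aut T|$. The
characters of degree $(q\pm1)/2$ are real-valued only for $q\equiv1\pmod4$, and then
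$N=(q-1)/2$ by parity. They are moved by the diagonal automorphisms, so that
$|G/{\pm1}|\le2fN(N+1)(2N+1)$. For $q=5,13,17,25$, this is $60$, $1092$, $2448$,
$15600$, whereas $\binom{N+7}{6}$ is $84$, $1716$, $5005$, $27132$. For $q\ge29$,
\eqref{aut} fails because $(N+5)(N+6)(N+7)>2880f$. Only $q=9$ remains.

$2^o$. By Proposition~\ref{large}, we may now assume that $T$ is in Table~1. Let
$Z\subset S$ be a long root subgroup, of order $q$, and $Q$ the unipotent radical of
its normaliser. The following facts are standard, cf.\ \cite{LS}. We have
$|Q|=q^{1+2k}$, and $Q/\ker\psi$ is extraspecial for every character $\psi\ne1$ of $Z$.
Hence $q^k$ divides $\dim V_\psi$. The conjugates of $Z$ are permuted by $\Aut T$, and
the stabiliser of $Z$ acts on $Z$ through $\Gamma L_1(q)$, a group of order $f(q-1)$.
Table~1 gives $k$ and the number $\nu$ of conjugates. In every row
\[
 \nu<q^{2k+3}/(q-1)^2 .
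\]
The normaliser of $Z$ in $S$ is transitive on the characters $\psi\ne1$, unless $T$ is
symplectic. In that case there are two orbits, which are complex conjugate if
$q\equiv3\pmod4$.

Let $W$ be the sum of the nonzero $V_\psi$, with one $\psi$ taken from each pair
$\psi\ne\bar\psi$.

$3^o$. Suppose that every $\psi\ne1$ occurs in $V$. Then
\[
 m\ge(q-1)q^k/2,\qquad |X(W)|\le\nu f(q-1)/2 .
\]
Proposition~\ref{orbit}(ii) yields $(q-1)^4q^{k-3}<24f$. So either $q=3$ and $k\le3$,
or $q=5$ and $k=1$.

For $T=L_n(q)$, the bound for $m$ can be doubled. Indeed, let $A\subset Q$ consist of
the matrices $1+\sum_{i>1}a_iE_{1i}$, with $Z=\{1+a_nE_{1n}\}$, and let
$\lambda(a)=\psi(a_n)$. Then $\dim V_\psi=q^k\dim V_\lambda$. The involution
$x=\diag(-1,-1,1,\dots,1)$ takes $\lambda$ to $\bar\lambda$. Hence $\omega(v,xw)$ is a
non-degenerate alternating form on $V_\lambda$, and $\dim V_\lambda$ is even.

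The groups $PSp_4(3)$ and $PSp_6(3)$ are in Table~3. For the others, the exact value
of $\nu$ contradicts Proposition~\ref{orbit}(ii):
\[
\begin{array}{c|cccccc}
T&L_3(3)&L_4(3)&L_5(3)&L_3(5)&\Omega_7(3)&PSp_8(3)\\ \hline
|X(W)|\le&52&520&4840&372&3640&3280\\
\binom{m+4}{3}\ge&120&1540&30856&2024&4495&4495
\end{array}
\]
\[
\begin{array}{c|ccccc}
T&U_3(3)&U_4(3)&U_5(3)&U_3(5)&PSp_4(5)\\ \hline
|X(W)|\le&28&280&2440&252&312\\
\binom{m+4}{3}\ge&35&286&4495&364&364
\end{array}
\]

$4^o$. Otherwise $T=PSp_{2n}(q)$ with $q\equiv1\pmod4$, and only $(q-1)/2$ non-trivial
characters of $Z$ occur in $V$. By \cite[Theorem~2.2]{GMST}, a non-trivial simple
module with this property is a Weil module. It is the odd one, since $N$ is even.
The stabiliser of $Z$ in $G$ preserves the set of characters that occur. Hence
\[
 m\ge(q-1)q^k/4,\qquad |X(W)|\le f(q^{2k+2}-1)/4 .
\]
Proposition~\ref{orbit}(ii) yields $(q-1)^3q^{k-2}<96f$, so $q$ is 5 or 9.
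\end{proof}

The two series left over have invariants of degree 8, as the next proof shows.

\begin{lem}
The modules in Proposition~\ref{odd} do not occur.
\end{lem}

\begin{proof}
Put $\kappa=q^{n-1}$. Realise $V$ as the space of odd functions of
$(x,y)\in\F_q\times\F_q^{n-1}$, with $Z$ acting by multiplication by $\psi(cx^2)$,
$c\in\F_q$. For $a\ne0$, let $W_a$ be the $Z$-eigenspace of functions supported on
$x=\pm a$. Then $\dim W_a=\kappa$ and $jW_a=W_{\iota a}$, where $\iota^2=-1$ in $\F_q$.

Each $W'\in X(W_a)$ is an eigenspace of a long root subgroup $Z'$. If $Z'$ commutes
with $Z$, then $c_4\ge0$. If not, then after conjugation by $Q$ we have $W'=\mathcal FW_b$
for some $b\neq0$. Here $\mathcal F$ is the Fourier transform in $x$, with kernel
$q^{-1/2}\psi(2xx')$. Write $\psi(2ab)=e^{i\alpha}$ and $\psi(2\iota ab)=e^{i\beta}$. On
the odd and the even functions of $x$, the blocks of $\mathcal F$ with rows $a,\iota a$
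and columns $b,\iota b$ are respectively
\[
 \frac{2i}{\sqrt q}\begin{pmatrix}\sin\alpha&\sin\beta\\ \sin\beta&-\sin\alpha\end{pmatrix},
 \qquad
 \frac{2}{\sqrt q}\begin{pmatrix}\cos\alpha&\cos\beta\\ \cos\beta&\cos\alpha\end{pmatrix}.
\]
They occur in $V$ with multiplicities $(\kappa+1)/2$ and $(\kappa-1)/2$. A block $M$
contributes to $D_{W_a}D_{W'}$ the eigenvalues of $JMJM^*$, where $J=\diag(1,-1)$. With
$z=\frac4q(\sin\alpha+i\sin\beta)^2$, these are $z,\bar z$ for the first block and
$-\re z$ (twice) for the second. So \eqref{ck} equals
\[
 |1-tz|^{-(\kappa+1)/2}\,(1+t\re z)^{-(\kappa-1)/2}.
\]

If $q=9$, then $z=\pm1/3$ or $\pm2i/3$. We obtain
$(1\mp t/3)^{-1}(1-t^2/9)^{-(\kappa-1)/2}$ or $(1+4t^2/9)^{-(\kappa+1)/4}$. Thus all
$c_4$ are non-negative, and their sum is positive.

If $q=5$, then $z=(\pm1\pm2i)/\sqrt5$, and
\[
 s_1=\pm\tfrac1{\sqrt5},\quad s_2=-\tfrac{\kappa+2}{5},\quad
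 s_3=\mp\tfrac{6\kappa+5}{5\sqrt5},\quad s_4=-\tfrac{3\kappa+4}{25}.
\]
By \eqref{newton}, $c_4=(\kappa-21)(\kappa+1)/200$. Each root subgroup gives one pair
in $X(W_a)$, and $5\kappa^2$ root subgroups do not commute with $Z$. So the sum of
the $c_4$ is at least $\binom{\kappa+3}{4}+\kappa^2(\kappa-21)(\kappa+1)/40$. This is
10 for $\kappa=5$, and it is positive for $\kappa\ge25$.

Both cases contradict Proposition~\ref{orbit}(i).
\end{proof}

\section{Groups of Lie type in characteristic two}

\noindent
Here $q=2^f$. If $T$ is not in Table~3, then its Schur multiplier has odd order and
$S=T$.

\begin{prop}
If $T$ is of Lie type in characteristic $2$ and is not in Table~3, then $T=U_n(q)$
with $n\ge5$.
\end{prop}

\begin{proof}
Proposition~\ref{large} disposes of the exceptional groups and of $U_3(q)$. By
Vinroot's theorems \cite{V1,V2}, all representations of $Sp_{2n}(q)$ and
$O^\pm_{2n}(q)$ are realisable over $\R$. Hence neither these groups nor the subgroups
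$\Omega^\pm_{2n}(q)$ of index 2 have simple symplectic modules. This includes
$U_4(q)\simeq\Omega_6^-(q)$.

By \cite[\S12]{Ze}, every simple $GL_n(q)$-module contains, with multiplicity one, a
character $u\mapsto\psi(\sum_{i\in I}u_{i,i+1})$ of the unitriangular group. Its
$SL_n(q)$-constituents are conjugate under diagonal matrices. So every simple
$SL_n(q)$-module has a one-dimensional eigenspace for a character of the
unitriangular group with values $\pm1$. An invariant symplectic form would be
non-degenerate on this line, which is absurd.
\end{proof}

\begin{prop}
If $T=U_n(q)$, $n\ge5$, is not in Table~3, then $V$ is a Weil module.
\end{prop}

\begin{proof}
Assume not. By \cite{TZ}, see also \cite{GMST}, a non-trivial simple module of
$SU_n(q)$, $n\ge5$, other than a Weil module has dimension
\[
 N\ge\frac{(q^n-1)(q^{n-1}-q^2)}{(q+1)(q^2-1)} .
\]
For $q\ge4$ this gives $N\ge\frac34q^{2n-4}$. Since $|\Aut T|<2fq^{n^2-1}$, the
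inequality \eqref{aut} excludes $n=5,6$. For $q=2$ these two groups are in Table~3.
So $n\ge7$.

$1^o$. We estimate one character value, in the manner of Gluck \cite{Gl}. Let $Q$ be
the unipotent radical of the stabiliser of an isotropic point in $SU_n(q)$, let $Z$ be
its centre, and let $L=SU_{n-2}(q)$ lie in a Levi subgroup. Take $g$ of order 3 in a
standard subgroup $SU_2(q)\subset L$. We have $V=V^Q\oplus[V^Z,Q]\oplus[V,Z]$.

Since $Q$ and its opposite generate $SU_n(q)$, we get $\dim V^Q\le N/2$.

The second summand is a sum of eigenspaces of $Q/Z$, indexed by nonzero vectors of the
natural $L$-module $\F_{q^2}^{n-2}$. An $L$-orbit consists of all nonzero vectors of a
given norm, so it has at least $q^{2n-5}/2$ elements. Fewer than $q^{2n-8}$ of them
are fixed by $g$. Hence the trace of $g$ on this summand is at most a quarter of its
dimension.

A simple $Q\langle g\rangle$-submodule $E$ of $[V,Z]$ is simple over $Q$, of dimension
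$q^{n-2}$. Representatives of $Q/Z$ give a basis of $\operatorname{End}E$, and every
coset fixed by $g$ has a fixed representative. So $|\tr_E g|^2=q^{2n-8}$, and the trace
is again at most a quarter of the dimension.

Thus $\chi(g)\le5N/8$, and the eigenspace $W$ of $g$ for $e^{2\pi i/3}$ has dimension
$m\ge N/8$.

$2^o$. Counting the non-degenerate planes, and the subgroups of order 3 in $SU_2(q)$,
we find
\[
 |X(W)|\le\frac{q^{2n-4}(q^n-(-1)^n)(q^{n-1}+(-1)^n)}{(q+1)(q^2-1)}\cdot\frac{q(q\pm1)}2,
 \qquad q\equiv\pm1\!\!\pmod3 .
\]
For $q\ge4$ this is less than $q^{4n-6}$, whereas $m^3/6\ge q^{6n-12}/7282$. For $q=2$
and $n\ge9$ it is less than $16^n/280$, whereas $N\ge4^n/19$ and $m\ge4^n/152$. In both
cases $|X(W)|<m^3/6$, a contradiction.

$3^o$. Let $q=2$ and $n=7$ or 8. As $3\nmid n$, we can write $g=g_1g_2^{-1}$, where
$g_1,g_2\in S$ are conjugate scalar multiples of unitary reflections of order 3. Then
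$\dim[V,g_1]\ge\frac12\dim[V,g]$. Since $N\ge847$, the eigenspace $W_1$ of $g_1$ for
$e^{2\pi i/3}$ has dimension at least $N/16>52$. But $|X(W_1)|$ is at most the number of
non-isotropic points, which is at most $10880<\binom{57}{3}$.
\end{proof}

The Weil modules of $SU_n(q)$ have odd dimension, except for one of dimension
$N=(q^n+(-1)^nq)/(q+1)$. By \cite{Ge}, this one extends to $PGU_n(q)$ with character
\begin{equation}\label{weil}
 \chi(g)=\frac{(-1)^n}{q+1}\sum_{\lambda^{q+1}=1}(-q)^{\dim\ker(g-\lambda)} .
\end{equation}
The next lemma also covers two groups of Table~3.

\begin{lem}\label{unitary}
$V$ is not this module if $n\ge5$ and $(n,q)\ne(6,2)$, or if $(n,q)=(3,8)$.
\end{lem}

\begin{proof}
$1^o$. Assume it is. As \eqref{weil} is real-valued, $PGU_n(q)$ preserves $\omega$. Let
$R$ be the cyclic group of order $q+1$ formed by the reflections in a non-isotropic
point. By \eqref{weil}, $\chi=-N/q$ on $R\setminus\{1\}$, so that $V^R=0$. Taking one
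character from each pair $\psi\ne\bar\psi$, we get $W$ with $m=N/2$.

The group $G$ permutes the subgroups $R$. Indeed, an automorphism of $S$ is induced by
at most one element of odd order of $Sp(V)$. The stabiliser of $R$ acts on it by
powers of $g\mapsto g^2$, and the $f$-th of these is the inversion. Hence
\[
 |X(W)|\le f\,q^{n-1}\,\frac{q^n-(-1)^n}{q+1}\le\tfrac32f(N+1)^2 .
\]
Since $\binom{m+4}{3}>N(N+1)^2/48$, we obtain $N<72f$. For $n\ge5$ this leaves $q=2$,
$n=5,7$.

$2^o$. For $U_3(8)$, choose the characters $\{1,3,4,7\}\subset\mathbb Z/9$. Doubling
takes this set to its negative. So $|X(W)|\le3648<4960=\binom{32}{3}$, a contradiction.

$3^o$. Let $q=2$ and $n=5$ or 7. Reflections in orthogonal points commute, and give
$c_4\ge0$. Two distinct non-orthogonal points span a degenerate plane. The reflections
$g,g'$ in them with the same eigenvalue are conjugate generators of $SL_2(3)$, whose
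central involution $x$ is a transvection. By \eqref{weil}, the eigenspaces of $x$ for
$1,-1$ have dimensions $2a,2b$, where $(a,b)=(1,4)$ for $n=5$ and $(5,16)$ for $n=7$.

As $g$ has no fixed vector, $V$ is a sum of linear characters of $SL_2(3)$ and of $b$
copies of its symplectic module of dimension 2. On the former, $g=g'$. On the latter,
$g$ and $g'$ are unit quaternions whose axes point to two vertices of a regular
tetrahedron. Since $D_W=\pm(g-g^{-1})/\sqrt{-3}$, the series \eqref{ck} is, up to the
sign of $t$,
\[
 (1-t)^{-a}\,(1+\tfrac23t+t^2)^{-b/2}.
\]
Thus $c_4=38/81$ for $n=5$ and $c_4=182/27$ for $n=7$. This contradicts
Proposition~\ref{orbit}(i).
\end{proof}

\section{On the remaining groups}\label{rest}

\noindent
The only sporadic simple group with characters of indicator $-1$ is $McL$, see
\cite{At}. Their degrees, 3520 and 4752, violate \eqref{aut}. So a sporadic $T$ has to
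occur through a double cover, and all remaining cases are in Table~3. That table
leaves seven possibilities for $(S,N)$. Two of them, $(U_3(8),56)$ and $(U_5(2),10)$,
are excluded by Lemma~\ref{unitary}. The following statement therefore completes the
proof of Theorem~\ref{main}.

\begin{prop}
The pair $(S,N)$ is none of $(2.Suz,220)$, $(2.J_2,6)$, $(2.J_2,14)$, $(2.G_2(4),12)$,
$(U_3(4),12)$.
\end{prop}

\begin{proof}
The facts on characters and subgroups are taken from \cite{At}.

$1^o$. The class $3A$ of $Suz$ has 45760 elements, and their lifts of order 3 have
trace $-50$ on $V$. This gives $m=90$ and $|X(W)|\le22880<\binom{94}{3}$.

$2^o$. The outer automorphism of $2.J_2$ interchanges the two characters of degree 6.
So $G=S$ if $N=6$, and $d(G)=12$ by \cite[Remark~3.4]{CS1}.

The faithful module of dimension 14 is $\wedge^3\C^6/\C^6$, on which $S$ acts through
$Sp_6$. By Proposition~\ref{moment}, $S$ has a quartic invariant. Since $[G:S]\le2$, the
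product of its translates shows that $d(G)\le8$.

$3^o$. Let $S=2.G_2(4)$. Its normaliser in $Sp(V)$ is $\tilde G=\langle S,\tau\rangle$,
where $\tau$ induces the outer automorphism and $\tau^2\in S$. We show that
$d(\tilde G)\le12$.

The group $S$ lies in a subgroup $6.Suz$ of $GL(V)$. By \cite{CS2}, the latter has a
homogeneous invariant $F$ of degree between 1 and 12. The polynomial $F+\tau F$ is
$\tilde G$-invariant, so assume $\tau F=-F$. Then the stabiliser $H\subsetneq PGL(V)$ of
the hypersurface $F=0$ contains $Suz$ and $\tau$. The least degree of a non-trivial
character of $Suz$ is $143=\dim\mathfrak{sl}(V)$. Hence $\operatorname{Lie}H=0$ and $H$ is
finite.

The group $Suz$ has no proper subgroup of index $\le12$ and no non-trivial projective
representation of degree $<12$. Also, 12 is neither a prime power nor a perfect power.
By Clifford theory, as in Proposition~\ref{simple}, $H$ is almost simple. Its socle
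contains $Suz$, because outer automorphism groups of simple groups are solvable. By
\cite{HM}, no larger simple group has an irreducible projective representation of
degree 12, so the socle is $Suz$. The outer automorphism of $Suz$ interchanges its two
projective representations of degree 12. Hence $H=Suz$. But $G_2(4)$ is maximal in
$Suz$, so $\tau\notin Suz$. This is a contradiction.

$4^o$. The group $\tilde G/{\pm1}=G_2(4){:}2$ contains $U_3(4){:}4=\Aut U_3(4)$. The
group $U_3(4)$ has trivial multiplier and only one non-trivial irreducible character of
degree $\le12$. Therefore its normaliser in $Sp_{12}$ is conjugate to a subgroup of
$\tilde G$, and $3^o$ applies.
\end{proof}

\begin{cor}\label{appl}
\leavevmode
\begin{itemize}
\item[\sf (i)] If $\chi\ne0$ is a real-valued character of a finite group, then
$\cs^k\chi$ contains the trivial character for some $1\le k\le12$.
\item[\sf (ii)] If $G\subset Sp_N(\C)$ is finite, then Tian's invariant satisfies
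$\alpha_G(\mathbb P^{N-1})\le12/N$.
\item[\sf (iii)] Let $M$ be a compact K\"ahler manifold with a holomorphic symplectic
form. If $\pi_1(M)$ is infinite, then $H^0(M,\cs^k\Omega^1_M)\ne0$ for some
$1\le k\le12$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) restates Theorem~\ref{main} for finite groups. For (ii), recall that
$\alpha_G$ is the infimum of the log canonical thresholds of the $G$-invariant effective
anticanonical $\mathbb Q$-divisors, see \cite{CS1}. An invariant hypersurface $D$ of
degree $d$ gives the divisor $(N/d)D$, whose threshold is at most $d/N$.

(iii) By the Beauville--Bogomolov theorem \cite{Be}, $M$ has a finite \'etale Galois
cover $A\times Y$, where $Y$ is simply connected and $A\ne0$ is a torus. The Galois
group acts on $V=H^0(A\times Y,\Omega^1)=H^0(A,\Omega^1)$ and preserves the symplectic
form given by the Poisson bivector. An invariant in $\cs^kV$ descends to $M$.
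\end{proof}

\section{Tables and examples}\label{tables}

\noindent
In Table~1, $[a]=(q^a-1)/(q-1)$, $E_6^+=E_6$ and $E_6^-={}^2E_6$.

\begin{center}
\begin{minipage}{\textwidth}\centering
{\sc Table 1.} Long root subgroups, $q$ odd\\[1ex]
\begin{tabular}{|l|c|l|}\hline
$T$&$k$&$\nu$\\ \hline\hline
$L_n(q)$, $n\ge3$&$n-2$&$[n][n-1]$\\
$U_n(q)$, $n\ge3$&$n-2$&$(q^n-(-1)^n)(q^{n-1}+(-1)^n)/(q^2-1)$\\
$PSp_{2n}(q)$, $n\ge2$&$n-1$&$[2n]$\\
$\Omega_{2n+1}(q)$, $n\ge3$&$2n-3$&$[2n](q^{2n-2}-1)/(q^2-1)$\\
$P\Omega^\pm_{2n}(q)$, $n\ge4$&$2n-4$&$[2n-2](q^n\mp1)(q^{n-2}\pm1)/(q^2-1)$\\
$G_2(q)$, $p>3$&2&$[6]$\\
${}^3D_4(q)$&4&$[12]/(q^2+1)$\\
$F_4(q)$&7&$[12](q^4+1)$\\
$E_6^\pm(q)$&10&$[12](q^4+1)(q^6\pm q^3+1)$\\
$E_7(q)$&16&$[14](q^6+1)(q^{18}-1)/(q^4-1)$\\
$E_8(q)$&28&$[30](q^{10}+1)(q^{24}-1)/(q^6-1)$\\ \hline
\end{tabular}
\end{minipage}
\end{center}

\medskip
Table~2 is used in Proposition~\ref{large}. Outside its first two rows, $q$ is even.

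\begin{center}
\begin{minipage}{\textwidth}\centering
{\sc Table 2.} Groups excluded by their order\\[1ex]
\begin{tabular}{|l|c|c|}\hline
$T$&$a$&$b$\\ \hline\hline
${}^2G_2(q)$, $q\ge27$&$fq^7$&$q^2-q$\\
$G_2(q)$, $p\le3$, $q\ge8$&$\gcd(2,q-1)fq^{14}$&$q^3-q$\\
$U_3(q)$, $q\ge16$&$2fq^8$&$q^2-q$\\
${}^2B_2(q)$, $q\ge32$&$fq^5$&$(q-1)\sqrt{q/2}$\\
${}^2F_4(q)$, $q\ge8$&$fq^{26}$&$q^4(q-1)\sqrt{q/2}$\\
$F_4(q)$, $q\ge4$&$2fq^{52}$&$q^{11}/4$\\
$\ast$\ \ ${}^3D_4(q)$, $q\ge4$&$3fq^{28}$&$q^7$\\
$\ast$\ \ $E_6^\pm(q)\ne{}^2E_6(2)$&$2fq^{78}$&$q^{16}/2$\\
$\ast$\ \ $E_7(q)$&$fq^{133}$&$q^{25}$\\
$\ast$\ \ $E_8(q)$&$fq^{248}$&$q^{45}$\\ \hline
\end{tabular}
\end{minipage}
\end{center}

\medskip
Table~3 gives an upper bound for $N$ that follows from \eqref{aut}. It then lists, from
\cite{At}, the even degrees within this bound of the irreducible characters of $T$ and
its double covers. For sporadic $T$, only the faithful characters of the double cover
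are listed. The degrees of the characters with indicator $-1$ are in bold.

\begin{center}
\begin{minipage}{\textwidth}\centering
{\sc Table 3.} The remaining groups\\[1ex]
\begin{tabular}{|l|r|l||l|r|l|}\hline
$T$&$N\le$&Degrees&$T$&$N\le$&Degrees\\ \hline\hline
$L_3(4)$&18&10&$PSp_4(3)$&12&4, 6, 10\\
$U_3(4)$&18&{\bf 12}&$PSp_6(3)$&132&14, 78\\
$U_3(8)$&58&{\bf 56}&$G_2(3)$&38&14\\
$U_5(2)$&46&{\bf 10}, 44&$M_{12}$&18&10, 12\\
$U_6(2)$&180&22, 56, 176&$M_{22}$&24&10\\
$Sp_6(2)$&26&8&$J_2$&26&{\bf 6}, {\bf 14}\\
$\Omega_8^+(2)$&90&8, 28, 50, 56, 84&$HS$&58&56\\
${}^2B_2(8)$&14&14&$Ru$&212&28\\
$G_2(4)$&78&{\bf 12}, 78&$Suz$&290&{\bf 220}\\
${}^3D_4(2)$&82&26, 52&$Fi_{22}$&700&352\\
${}^2F_4(2)'$&48&26&$Co_1$&3800&24, 2024, 2576\\
$F_4(2)$&1300&52&$B$&1300000&96256\\
${}^2E_6(2)$&27000&1938, 2432&&&\\ \hline
\end{tabular}
\end{minipage}
\end{center}

\medskip
\noindent{\bf Examples.} 1. Let $\Gamma\subset SL_2$ be the binary icosahedral group, whose
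basic invariants have degrees $12,20,30$. The wreath product $\Gamma\wr S_n\subset Sp_{2n}$
is irreducible and has $d=12$. So Theorem~\ref{main} is sharp in every even dimension.
The group $2.J_2\subset Sp_6$ is a primitive example.

2. Reductivity cannot be omitted. Let $W\subset V$ be Lagrangian. Let $G$ be generated by
the unipotent radical of its stabiliser in $Sp(V)$ and by an element acting on $V/W$ as a
scalar of order $r$. The invariants of the radical are the functions on $V/W$. Hence the
first invariant of $G$ has degree $r$.

\end{document}
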